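# Sums of Squares at Polynomial Sizes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A real composition formula of size $[r,s,m]$ writes the product of a sum of $r$ squares and a sum of $s$ squares as a sum of $m$ squares of bilinear forms. The Hurwitz–Radon construction achieves $m=s$, but it needs $s$ to be exponential in $r$. Whether $m=O(s)$ is possible with $s$ polynomial in $r$ is a question that the classical topological bounds cannot decide. We show that it is not. For every $d\ge1$, a real formula with $s\le r^d$ satisfies $m\ge s\,r^{\gamma}/14$, where $\gamma=e^{-37d}$. The coefficients are arbitrary real numbers. The proof studies the moments of a two-copy operator attached to the formula. These moments decay slowly when $m/s$ is small, while a cancellation in odd tensor powers forces them to decay quickly. It follows that real or complex orthogonal space–time block codes of any fixed positive rate for $n$ antennas need delay $n^{\Omega(\log\log n)}$, even with linear processing. The argument tolerates errors, so it also bounds from below the number of measurements of an accurate restricted isometry on rank-one matrices.

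## 1. Introduction

Multiplicativity of the norm is a basic feature of the complex numbers, the quaternions and the octonions. Hurwitz (1898) asked how far it extends. A *real composition formula of size* $[r,s,m]$ is an identity

$$(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=z_1^2+\dots+z_m^2, \tag{1}$$

in which every $z_j$ is a real bilinear form in $x$ and $y$. One always has $m\ge s$, and $m=rs$ is always possible. Hurwitz (1923) and Radon (1922) settled the case $m=s$. It requires $r\le 2\log_2 s+2$, and it is attained with $s=2^{\lceil r/2\rceil}$. For smaller $s$, little is known about the least *overhead* $m/s$; see Shapiro (2000).

The overhead matters outside algebra. In wireless communication, (1) is an orthogonal space–time block code with $r$ antennas, rate $s/m$ and delay $m$. Tarokh et al. (1999) posed the problem of finding the least delay at a given rate, and their constant-rate codes have exponential delay. In low-rank matrix recovery, (1) is a linear map that preserves the norm of every rank-one matrix, which is the exact form of the restricted isometry property of Recht et al. (2010). Random maps preserve these norms up to a fixed relative error with $O(r+s)$ measurements (Candès and Plan 2011). Both settings lead to the same question. Can an exact formula have bounded overhead when $s$ is only a power of $r$?

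Published lower bounds follow two main lines. The first is topological and begins with Hopf (1941) and Stiefel (1941). It uses the fact that the bilinear map in (1) has no zero divisors. Polynomial multiplication has this property with $m=r+s-1$, so that fact alone cannot force an overhead above $2$ when $r\le s$. The second line restricts the coefficients and argues combinatorially. Hrubeš et al. (2013) proved $m=\Omega(r^{6/5})$ for integer formulas with $s=r$. Adams et al. (2007) proved an exponential delay bound for complex designs that use no linear processing and attain the maximal rate of Liang (2003). In the other direction, Hrubeš (2024) constructed formulas of size $[r,r,O(r^{1.62})]$ with complex coefficients, and Zhang and Zhu (2026) showed that the admissible sizes over $\mathbb R$ and $\mathbb C$ differ.

In this paper we answer the question in the negative. For every $d\ge 1$, every real formula satisfies

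$$s\le r^d\quad\Longrightarrow\quad m\ \ge\ \tfrac1{14}\,s\,r^{\exp(-37d)}. \tag{2}$$

Thus the overhead is a positive power of $r$ in every polynomial regime, however unbalanced. We know of no earlier bound of this form for large $d$, even for integer coefficients. The same proof covers identities that hold only approximately.

Our method averages the tensor squares of the coefficient matrices and compares the even moments $R_\ell$ of the resulting operator. A small overhead gives this operator a large eigenvalue, so the moments cannot decay quickly. We prove that the identity (1) makes $R_\ell/R_{\ell-1}$ at most a constant times $r^{-c/\ell}$. The harmonic series diverges, so the total decay eventually exceeds every fixed power of $r$.

Several tools are borrowed from quantum information and operator spaces. The sign cancellation in Theorem 1 is an instance of partial transposition (Peres 1996). The test vectors in Theorem 2 are matrix product states (Fannes et al. 1992), normalized as in the maximal correlation of Beigi (2013). The duality step in that theorem comes from the operator Hilbert space of Pisier (1996). The large eigenvalue is found with the test vector of Hayden and Winter (2008). Comparing large spectra at polynomially related thresholds is an idea used in additive combinatorics by Ben-Sasson and Zewi (2011). We prove what we need from these tools, and we assume only standard matrix analysis.

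Section 2 sets up the problem. Section 3 states the main theorems, and Section 4 applies them. Section 5 concludes. The proofs of the theorems are in the Appendix.

## 2. Methodology and Model Specification

### 2.1. Composition Formulas as a Matrix System

All vectors and matrices are real unless stated otherwise. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, $\|\cdot\|_p$ for the Schatten norm, and $\langle\cdot,\cdot\rangle$ for the Euclidean or Frobenius inner product. The symbol $\mathbb E_u$ denotes the average over $u\in\{1,\dots,r\}$. Logarithms are natural.

Write $z=\sum_i x_iA_iy$ with $A_i\in\mathbb R^{m\times s}$. Comparing coefficients shows that (1) is equivalent to

$$A_i^\top A_i=I_s,\qquad A_i^\top A_j+A_j^\top A_i=0\quad(i\ne j). \tag{3}$$

Put $N=s+m$ and $H=\mathbb R^s\oplus\mathbb R^m$. Let $P$ and $Q=I-P$ be the projections onto the two summands. We regard $A_i$ as an $N\times N$ matrix that maps the first summand to the second and vanishes on the second. With $D_i=A_i+A_i^\top$ we have

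$$A_iA_j=0,\qquad PD_i=A_i^\top=D_iQ,\qquad QD_i=A_i=D_iP,\qquad \|D_i\|=\|A_i\|. \tag{4}$$

For $U=(u_1,\dots,u_t)$, we write $A_U=A_{u_1}\otimes\dots\otimes A_{u_t}$, and $\mathbb E_U$ is the average over all $r^t$ tuples.

### 2.2. The Two-Copy Operator and Its Realignment

Our central objects are the symmetric operator $\Phi$ on $H\otimes H$ and its even moments:

$$\Phi=\mathbb E_u\,D_u\otimes D_u,\qquad R_\ell=\|\Phi^\ell\|_F^2=\operatorname{tr}\Phi^{2\ell}.$$

In particular $R_0=N^2$. A *random word of length* $\ell$ is a product $w=D_{u_1}\cdots D_{u_\ell}$ with independent uniform indices. Then $\Phi^\ell=\mathbb E\,w\otimes w$.

Let $\mathcal M$ be the Euclidean space of $N\times N$ matrices. The *realignment* sends an operator $X$ on $H\otimes H$ to an operator $X^\sharp$ on $\mathcal M$. It is the linear map defined by

$$(a\otimes b)^\sharp(M)=\langle b,M\rangle\,a .$$

Realignment only permutes matrix entries, so it preserves the Frobenius inner product. If $\Lambda_u$ denotes the operator $M\mapsto A_u^\top M$, then

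$$\big((A_u^\top\otimes I)X\big)^\sharp=\Lambda_uX^\sharp. \tag{5}$$

We call $\Psi$ a *Gram operator* if $\Psi=(\mathbb E\,w\otimes w)^\sharp$ for a finitely supported random matrix $w\in\mathcal M$ with $\|w\|\le1$. Such an operator is positive semidefinite, since $\langle M,\Psi M\rangle=\mathbb E\langle w,M\rangle^2$.

### 2.3. Technical Assumptions

We work under a relaxation of (3).

**Assumption 1.** *We have $m\ge s$ and $0\le\delta\le1/3$, and:*

1. *$\|A_i\|\le1$ for all $i$;*
2. *$\mathbb E_u\|A_u\|_F^2\ge s/2$;*
3. *$\|A_i^\top A_j+A_j^\top A_i\|\le2\delta$ for all $i\ne j$.*

An exact formula satisfies Assumption 1 with $\delta=0$. The first condition makes $\Phi$ a contraction, and the second excludes matrices that are nearly zero. The third involves only pairs of matrices. Throughout, we use the parameters

$$K=\frac ms,\qquad \omega=\delta+\frac1r,\qquad q=\frac1\omega,\qquad \varepsilon=4(\omega\log N)^{1/4}.$$

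For an exact formula, $q=r$.

## 3. Main Theoretical Results

We begin with a bound on all tensor powers of the system.

**Theorem 1.** *Under Assumption 1, for all $t,n\ge1$ and all $\eta,\zeta\in H^{\otimes t}\otimes\mathbb R^n$,*

$$\mathbb E_U\big\langle\zeta,(A_U\otimes I_n)\eta\big\rangle^2\le(2t\omega)^{t/2}\,\|\eta\|^2\|\zeta\|^2 .$$

**Remark 1 (Role of the Real Field).** The proof combines a sign cancellation with the positive semidefiniteness of the block matrix $(A_i^\top A_j)$. Positivity fails for complex coefficients, and our results say nothing about that version of (1).

Applying Theorem 1 to vectors built from a long ring of identical tensors gives the following inequality.

**Theorem 2.** *Let Assumption 1 hold. Let $V,W$ be operators on $H\otimes H$, let $\Psi_1,\Psi_2$ be Gram operators, and let $X_1,\dots,X_r$ be operators on $\mathcal M$ of norm at most one. Then*

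$$\Big|\mathbb E_u\Big\langle\big(W^\top(A_u^\top\otimes I)V\big)^\sharp,\ \Psi_1^{1/2}X_u\Psi_2^{1/2}\Big\rangle\Big|\le\varepsilon\,\|V\|_F\|W\|_F .$$

The dimension enters this bound only through $\log N$. We apply it with $V=\Phi^\ell$ and with $W$ a spectral projection of $\Phi$.

**Theorem 3.** *Under Assumption 1, for every $\ell\ge1$,*

$$R_\ell\ \ge\ (4K)^{-\ell}\qquad\text{and}\qquad \frac{R_\ell}{R_{\ell-1}}\ \le\ \sqrt{12}\;\varepsilon^{1/(2\ell+2)} .$$

The two estimates pull in opposite directions. Combining them gives the main result.

**Theorem 4.** *Under Assumption 1, for every integer $L\ge1$,*

$$\log\Big(1+\frac L2\Big)\,\log\frac{q}{256\log N}\ \le\ 16\log N+8L\log(14K). \tag{6}$$

*In particular, if $s\le q^d$ for a real number $d\ge1$, then*

$$m\ \ge\ \tfrac1{14}\,s\,q^{\exp(-37d)}. \tag{7}$$

**Remark 2 (Dependence on the Aspect Ratio).** The exponent in (7) cannot be bounded below by a positive constant for all $r$ and $s$. Indeed, the Hurwitz–Radon formulas have $m=s=2^{\lceil r/2\rceil}$. We have not optimized the constants, and (7) is of asymptotic interest only.

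## 4. Applications

### 4.1. Composition Formulas

By (3), a real formula satisfies Assumption 1 with $q=r$. Theorem 4 therefore proves (2), and we obtain the following statement.

**Corollary 1.** *If real formulas of size $[r,s,m]$ satisfy $m\le s\,r^{o(1)}$ as $r\to\infty$, then $\log s/\log r\to\infty$.*

### 4.2. Orthogonal Space–Time Block Codes

An orthogonal design for $n$ antennas is a $p\times n$ matrix $\mathcal G(z)$ with $\mathcal G(z)^*\mathcal G(z)=\|z\|^2I_n$. In a real design, the entries are real linear forms in $z\in\mathbb R^k$. In a complex design, they are complex linear combinations of the coordinates of $z\in\mathbb C^k$ and their conjugates. Allowing arbitrary linear forms is called linear processing. The delay is $p$ and the rate is $R=k/p$.

**Corollary 2.** *Every real or complex orthogonal design with $n\ge2$ antennas, rate $R$ and delay $p$ satisfies*

$$\log p\ \ge\ \frac{\log n}{37}\,\log\frac{\log n}{\log(14/R)} .$$

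To see this, note that $(x,z)\mapsto\mathcal G(z)x$ is a real formula of size $[n,k,p]$ in the real case and $[2n,2k,2p]$ in the complex case. Hence $n,k\le p$. Put $d=\log p/\log n\ge1$. Then $k\le n^d$ and $2k\le(2n)^d$, so (2) gives $14/R\ge n^{\exp(-37d)}$ in both cases. Taking logarithms twice proves the corollary.

Thus any fixed positive rate requires delay $n^{\Omega(\log\log n)}$, and polynomial delay forces a polynomially small rate.

### 4.3. Restricted Isometries

**Corollary 3.** *Let $0\le\delta\le1/3$, and let $\mathcal A:\mathbb R^{r\times s}\to\mathbb R^m$ be a linear map with*

$$(1-\delta)\|X\|_F^2\le\|\mathcal A(X)\|^2\le(1+\delta)\|X\|_F^2$$

*for all $X$ of rank one. Put $q=1/(\delta+1/r)$. If $s\le q^d$ with $d\ge1$, then (7) holds.*

Indeed, define $A(x)y=\mathcal A(xy^\top)$, so that $\|A(x)^\top A(x)-\|x\|^2I\|\le\delta\|x\|^2$. Put $A_i=(1+\delta)^{-1/2}A(e_i)$. Taking $x=e_i$ gives $m\ge s$ and the first two conditions of Assumption 1. Subtracting the estimates for $x=e_i+e_j$ and $x=e_i-e_j$ gives the third.

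For $r\le s$ and $\delta>0$, Gaussian maps have this property with $m=O(s/\delta^2)$, by the theorem of Gordon (1988). So when $r\le s$ and both $s$ and $1/\delta\le r$ are fixed positive powers of $r$, the least overhead lies between two positive powers of $1/\delta$.

## 5. Conclusion

Real composition formulas cannot have both polynomial size and subpolynomial overhead. In particular, no orthogonal space–time block code has constant rate and polynomial delay. Our bounds do not determine the optimal exponent in (2), nor the exact growth of the delay at a fixed rate. The corresponding lower bound for complex coefficients would need a replacement for positivity.

---

# Appendix: Technical Proofs

## Proof of Theorem 1

Put $b_0=1$ and

$$b_j=r^{-j}\sup\Big\{\Big\|\sum_U\xi_UA_U\Big\|^2:\ \xi\in(\mathbb R^r)^{\otimes j},\ \|\xi\|=1\Big\}.$$

By duality in $(\mathbb R^r)^{\otimes t}$, the left side in the theorem is at most $b_t\|\eta\|^2\|\zeta\|^2$. It suffices to prove $b_t\le(2t\omega)^{t/2}$.

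**Step 1.1: The Block Gram Matrix.**
Let $G$ be the operator on $\mathbb R^r\otimes H$ with blocks $G_{uv}=A_u^\top A_v/r$. Since $\|[A_1\ \cdots\ A_r]\|^2\le r$, we have $0\preceq G\preceq I$. Write $G=G^++G^-$, where

$$G^\pm_{uv}=\frac{A_u^\top A_v\pm A_v^\top A_u}{2r}.$$

The operator $G^+$ is symmetric. In each of its block rows, the norms of the blocks sum to at most $(1+(r-1)\delta)/r\le\omega$. Hence $\|G^+\|\le\omega$. Also $G^-_{vu}=-G^-_{uv}$.

Fix unit vectors $\xi\in(\mathbb R^r)^{\otimes j}$ and $y\in H^{\otimes j}$. For an operator $X$ on $(\mathbb R^r\otimes H)^{\otimes j}$, let $[X]$ denote its quadratic form at $\xi\otimes y$, with the tensor factors reordered. Then

$$[G^{\otimes j}]=r^{-j}\Big\|\sum_U\xi_UA_Uy\Big\|^2 .$$

For $J\subseteq\{1,\dots,j\}$, let $G_J$ act as $G$ in the positions in $J$ and as the identity elsewhere. Expand $\xi=\sum_a\xi_a\otimes e_a$ and $y=\sum_b y_b\otimes e_b$ in orthonormal bases of the positions outside $J$. This gives

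$$[G_J]\le b_{|J|}\sum_{a,b}\|\xi_a\|^2\|y_b\|^2=b_{|J|}. \tag{A.1}$$

Since $G^{\otimes j}\preceq G^{\otimes(j-1)}\otimes I$, it follows that $b_j\le b_{j-1}$.

**Step 1.2: Cancellation in Odd Powers.**
We have

$$[(G^-)^{\otimes j}]=\sum_{U,U'}\xi_U\xi_{U'}\big\langle y,\ (G^-_{u_1u'_1}\otimes\dots\otimes G^-_{u_ju'_j})\,y\big\rangle .$$

Exchanging $U$ and $U'$ multiplies this sum by $(-1)^j$. Therefore $[(G-G^+)^{\otimes j}]=0$ when $j$ is odd.

Expand this tensor power. Consider the term with $G$ in the positions in $J$ and $-G^+$ elsewhere. Because $G\succeq0$, it lies between $\pm\omega^{j-|J|}G_J$ in the semidefinite order. By (A.1),

$$b_j\le\sum_{k=1}^j\binom jk\omega^kb_{j-k}\qquad(j\text{ odd}). \tag{A.2}$$

**Step 1.3: Solving the Recursion.**
Put $x=2t\omega$. If $x\ge1$, the claim follows from $b_t\le1$. Otherwise we show by induction that $b_j\le x^{\lceil j/2\rceil}$ for $0\le j\le t$.

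For even $j\ge2$, this follows from $b_j\le b_{j-1}$. For odd $j$, inequality (A.2) gives

$$b_j\le\sum_{k=1}^j\frac{(x/2)^k}{k!}\,x^{(j-k)/2}\le(e^{1/2}-1)\,x^{(j+1)/2}\le x^{(j+1)/2}. \qquad\blacksquare$$

## Proof of Theorem 2

Write $B_u=A_u^\top\otimes I$ and $E_u=(W^\top B_uV)^\sharp$. The indices $a,b$ range over the standard basis of $H\otimes H$.

**Step 2.1: Normalizing $V$ and $W$.**
Reshape row $a$ of $V$ into the matrix $V^a\in\mathcal M$ with entries $V^a_{\alpha\beta}=V_{a,(\alpha,\beta)}$. Define $W^b$ in the same way. The definition of the realignment gives

$$E_u(M)=\sum_{a,b}(B_u)_{ba}\,W^bM(V^a)^\top .$$

Put $\kappa_1=\sum_aV^a(V^a)^\top$ and $\kappa_2=\sum_a(V^a)^\top V^a$. Both have trace $\|V\|_F^2$. Define $\lambda_1,\lambda_2$ from $W$ in the same way.

We may assume that these four matrices are invertible. Indeed, their determinants are polynomials in $(V,W)$ that do not vanish at $V=W=I$, and both sides of the theorem are continuous. Set

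$$g^a=\kappa_1^{-1/4}V^a\kappa_2^{-1/4},\qquad h^b=\lambda_1^{-1/4}W^b\lambda_2^{-1/4},\qquad \widetilde E_u(M)=\sum_{a,b}(B_u)_{ba}\,h^bM(g^a)^\top .$$

The operators $\Omega_i(M)=\lambda_i^{1/4}M\kappa_i^{1/4}$ are symmetric on $\mathcal M$, and

$$E_u=\Omega_1\widetilde E_u\Omega_2. \tag{A.3}$$

We claim that $\Gamma(M)=\sum_ag^aM(g^a)^\top$ has norm at most one as an operator on $\mathcal M$. We have $\Gamma(\kappa_2^{1/2})=\kappa_1^{1/2}$ and $\Gamma^\top(\kappa_1^{1/2})=\kappa_2^{1/2}$. Thus $\Gamma^\top\Gamma$ is similar to the operator

$$\Theta(M)=\kappa_2^{-1/4}\,\Gamma^\top\Gamma\big(\kappa_2^{1/4}M\kappa_2^{1/4}\big)\,\kappa_2^{-1/4},$$

which has the form $\Theta(M)=\sum_jc_jMc_j^\top$ with $\sum_jc_jc_j^\top=\Theta(I)=I$. The block row $[c_1\ c_2\ \cdots]$ is a contraction, so $\|\Theta(M)\|\le\|M\|$ for every $M$. Hence no eigenvalue of $\Gamma^\top\Gamma$ exceeds one, which proves the claim. The same holds with $h$ in place of $g$.

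**Step 2.2: Bounding the Transfer Operator.**
Let $\mathcal T=\mathbb E_u\,\widetilde E_u\otimes\widetilde E_u$. We show that $\|\mathcal T\|\le\varepsilon^2$.

For even $t$, define $\eta\in(H\otimes H)^{\otimes t}$ by

$$\eta_{a_1\dots a_t}=\operatorname{tr}\big(g^{a_1}(g^{a_2})^\top\cdots g^{a_{t-1}}(g^{a_t})^\top\big).$$

Define $\zeta$ by the same formula with $h$ in place of $g$. The matrix of $M\mapsto hMg^\top$ is $h\otimes g$, and $\operatorname{tr}X\cdot\operatorname{tr}Y=\operatorname{tr}(X\otimes Y)$. By Step 2.1, therefore,

$$\|\eta\|^2=\operatorname{tr}(\Gamma\Gamma^\top)^{t/2}\le N^2,$$

and likewise $\|\zeta\|^2\le N^2$. The same computation gives

$$\big\langle\zeta,(B_{u_1}\otimes\dots\otimes B_{u_t})\eta\big\rangle=\operatorname{tr}\big(\widetilde E_{u_1}\widetilde E_{u_2}^\top\cdots\widetilde E_{u_{t-1}}\widetilde E_{u_t}^\top\big).$$

Square this identity and average over $U$. The right side becomes $\operatorname{tr}(\mathcal T\mathcal T^\top)^{t/2}\ge\|\mathcal T\|^t$. After reordering the factors, $B_{u_1}\otimes\dots\otimes B_{u_t}$ is $A_U^\top\otimes I$. So Theorem 1, with $\eta$ and $\zeta$ exchanged, bounds the left side. We obtain

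$$\|\mathcal T\|\le N^{4/t}(2t\omega)^{1/2}.$$

Choose $t=2\lceil2\log N\rceil$. Since $N\ge2$, we have $4\log N\le t\le7\log N$. Hence

$$\|\mathcal T\|\le e\,(14\,\omega\log N)^{1/2}\le\varepsilon^2. \tag{A.4}$$

**Step 2.3: Duality.**
Put $Y_i=\Omega_i\Psi_i^{1/2}$ for $i=1,2$. Let $w$ be the random contraction that defines $\Psi_i$. Hölder's inequality for Schatten norms gives

$$\|Y_i\|_F^2=\mathbb E\big\|\lambda_i^{1/4}w\kappa_i^{1/4}\big\|_F^2\le\|\lambda_i^{1/4}\|_4^2\,\|\kappa_i^{1/4}\|_4^2=\|W\|_F\|V\|_F. \tag{A.5}$$

Take polar decompositions $Y_i=\sigma_iO_i$, with $\sigma_i\succeq0$ and $O_i$ orthogonal, and put $X_u'=O_1X_uO_2^\top$. By (A.3),

$$\big\langle E_u,\Psi_1^{1/2}X_u\Psi_2^{1/2}\big\rangle=\big\langle\widetilde E_u,\sigma_1X_u'\sigma_2\big\rangle=\big\langle\sigma_1^{1/2}\widetilde E_u\sigma_2^{1/2},\ \sigma_1^{1/2}X_u'\sigma_2^{1/2}\big\rangle .$$

For the second argument, Hölder's inequality gives $\|\sigma_1^{1/2}X_u'\sigma_2^{1/2}\|_F^2\le\|\sigma_1\|_F\|\sigma_2\|_F$. For the first, note that $\mathcal T$ is the matrix of $\sigma\mapsto\mathbb E_u\widetilde E_u\sigma\widetilde E_u^\top$. Thus

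$$\mathbb E_u\big\|\sigma_1^{1/2}\widetilde E_u\sigma_2^{1/2}\big\|_F^2=\big\langle\sigma_1,\mathbb E_u\widetilde E_u\sigma_2\widetilde E_u^\top\big\rangle\le\|\mathcal T\|\,\|\sigma_1\|_F\|\sigma_2\|_F .$$

By the Cauchy–Schwarz inequality, the left side in the theorem is at most $\|\mathcal T\|^{1/2}\|Y_1\|_F\|Y_2\|_F$. Now apply (A.4) and (A.5). $\blacksquare$

## Proof of Theorem 3

**Step 3.1: The Lower Bound.**
Identify $H\otimes H$ with $\mathcal M$, so that $\Phi$ acts as $M\mapsto\mathbb E_uD_uMD_u$. By (4),

$$\langle Q,\Phi(P)\rangle=\mathbb E_u\|A_u\|_F^2\ge s/2,\qquad\|P\|_F\|Q\|_F=\sqrt{sm}.$$

Hence $\|\Phi\|^2\ge1/(4K)$ and $R_\ell\ge\|\Phi\|^{2\ell}\ge(4K)^{-\ell}$.

For the upper bound, put

$$\rho=R_\ell/R_{\ell-1}\in(0,1],\qquad\theta=\rho^2/12 .$$

We must show that $\theta^{\ell+1}\le\varepsilon$. Since $\omega\le4/3$ and $N\ge2$, we have $2\omega\le\varepsilon$. So the claim is immediate if $\theta\le2\omega$, and we assume from now on that $\theta>2\omega$.

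**Step 3.2: Two Gram Operators.**
Define

$$\Psi_2=(\Phi^\ell)^\sharp,\qquad\Psi_1=\mathbb E_u\,\Lambda_u\Psi_2\Lambda_u^\top=\big((P\otimes P)\Phi^{\ell+1}\big)^\sharp .$$

These are the Gram operators of $w$ and of $A_u^\top w=PD_uw$, where $w$ is a random word of length $\ell$. We have $\|\Psi_2\|_F^2=R_\ell$. Put $S=\|\Psi_1\|_F^2$.

Let $v$ be a random word of length $2\ell+2$. Then $R_{\ell+1}=\mathbb E(\operatorname{tr}v)^2$ and $S=\mathbb E(\operatorname{tr}Pv)^2$. By $QD_u=D_uP$ and cyclicity of the trace, $\operatorname{tr}Qv$ has the same distribution as $\operatorname{tr}Pv$. Since $\operatorname{tr}v=\operatorname{tr}Pv+\operatorname{tr}Qv$, it follows that $R_{\ell+1}\le4S$.

Also $R_\ell=\langle\Phi^{\ell-1},\Phi^{\ell+1}\rangle$, so $R_\ell^2\le R_{\ell-1}R_{\ell+1}$. Therefore

$$S\ge\rho R_\ell/4. \tag{A.6}$$

**Step 3.3: A Large Correlation.**
Put $C_u=\Psi_1^{1/2}\Lambda_u\Psi_2^{1/2}$. By the definition of $\Psi_1$,

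$$\mathbb E_u\|C_u\|_F^2=\mathbb E_u\operatorname{tr}\big(\Psi_1\Lambda_u\Psi_2\Lambda_u^\top\big)=S. \tag{A.7}$$

Using (5), define

$$Z=\mathbb E_u\big\langle\big((A_u^\top\otimes I)\Phi^\ell\big)^\sharp,C_u\big\rangle=\mathbb E_u\langle\Lambda_u\Psi_2,C_u\rangle=\mathbb E_u\big\|\Psi_1^{1/4}\Lambda_u\Psi_2^{3/4}\big\|_F^2 .$$

Since $\|\Lambda_u\|\le1$, Hölder's inequality gives

$$\big\|\Psi_1^{3/4}\Lambda_u\Psi_2^{1/4}\big\|_F\le\|\Psi_1^{3/4}\|_{8/3}\,\|\Psi_2^{1/4}\|_8=S^{3/8}R_\ell^{1/8}.$$

By (A.7) and the Cauchy–Schwarz inequality,

$$S=\mathbb E_u\big\langle\Psi_1^{1/4}\Lambda_u\Psi_2^{3/4},\ \Psi_1^{3/4}\Lambda_u\Psi_2^{1/4}\big\rangle\le Z^{1/2}S^{3/8}R_\ell^{1/8}.$$

Together with (A.6) and $4^{3/4}<3$, this yields

$$Z\ \ge\ S^{5/4}R_\ell^{-1/4}\ \ge\ (\rho/4)^{3/4}(SR_\ell)^{1/2}\ \ge\ \frac\rho3\,(SR_\ell)^{1/2}. \tag{A.8}$$

**Step 3.4: Inserting a Spectral Projection.**
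By (4), $A_u^\top D_i=A_u^\top A_i$ and $D_iA_u=A_i^\top A_u$. Hence

$$(A_u^\top\otimes I)\Phi+\Phi(A_u\otimes I)=\frac1r\sum_{i=1}^r\big(A_u^\top A_i+A_i^\top A_u\big)\otimes D_i .$$

By Assumption 1, the right side has norm at most $2\omega$.

Let $\Pi$ be the spectral projection of $\Phi$ onto the eigenvalues of absolute value at least $\theta$. Then

$$\|(I-\Pi)\Phi\|\le\theta,\qquad\|\Pi\|_F^2\le\theta^{-2\ell}R_\ell .$$

The identity above now gives $\|(I-\Pi)(A_u^\top\otimes I)\Phi\|\le\theta+2\omega\le2\theta$. Multiplying by $\Phi^{\ell-1}$ on the right, we obtain

$$\big\|(I-\Pi)(A_u^\top\otimes I)\Phi^\ell\big\|_F\le2\theta R_{\ell-1}^{1/2}=\frac{\rho^{3/2}}6R_\ell^{1/2}\le\frac\rho6R_\ell^{1/2}. \tag{A.9}$$

**Step 3.5: Combining the Bounds.**
In the definition of $Z$, multiply $(A_u^\top\otimes I)\Phi^\ell$ on the left by $\Pi+(I-\Pi)$. Bound the first resulting term by Theorem 2, with $W=\Pi$, $V=\Phi^\ell$ and $X_u=\Lambda_u$. Bound the second by the Cauchy–Schwarz inequality, (A.7) and (A.9). This gives

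$$Z\le\varepsilon\,\theta^{-\ell}R_\ell+\frac\rho6(SR_\ell)^{1/2}.$$

Compare this with (A.8) and use (A.6):

$$\varepsilon\,\theta^{-\ell}R_\ell\ \ge\ \frac\rho6(SR_\ell)^{1/2}\ \ge\ \frac{\rho^{3/2}}{12}R_\ell\ \ge\ \theta R_\ell .$$

Thus $\theta^{\ell+1}\le\varepsilon$. $\blacksquare$

## Proof of Theorem 4

**Proof of (6).**
We have $\log\big(q/(256\log N)\big)=4\log(1/\varepsilon)$. If $\varepsilon\ge1$, the left side of (6) is not positive and there is nothing to prove.

Suppose that $\varepsilon<1$. Multiplying the upper bounds in Theorem 3 for $\ell=1,\dots,L$ gives

$$\frac{(4K)^{-L}}{N^2}\le\frac{R_L}{R_0}\le12^{L/2}\,\varepsilon^{h/2},\qquad h=\sum_{\ell=1}^L\frac1{\ell+1}\ge\log\Big(1+\frac L2\Big).$$

Since $4\sqrt{12}<14$, taking logarithms gives

$$\frac h2\log\frac1\varepsilon\le2\log N+L\log(14K).$$

Multiplying by $8$ proves (6).

**Proof of (7).**
Put $\gamma=e^{-37d}$ and suppose that $14K<q^\gamma$. Since $K\ge1$, this forces $\log q>e^{37d}$. Also $N\le2Ks\le q^{d+1}$. Hence

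$$256\log N\le256(d+1)\log q\le256(\log q)^2\le q^{1/2}.$$

Choose $L=\lfloor2e^{34d}\rfloor$, so that $\log(1+L/2)\ge34d$. The left side of (6) is then at least $17d\log q$. Since $N\le2Kq^d$ and $L\ge16$, the right side is at most $16d\log q+9L\log(14K)$. It follows that

$$\log q\ \le\ 9L\log(14K)\ <\ 18e^{34d}\gamma\log q\ \le\ 18e^{-3}\log q\ <\ \log q .$$

This contradiction proves (7). $\blacksquare$
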